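\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{defi}{Definition}
\newtheorem*{quest}{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\dimN}{\dim_{\mathrm N}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Nagata dimension of branch sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a scale-invariant form of the Chernavskii--V\"ais\"al\"a theorem: every compact part of the branch set of a non-constant quasiregular map in dimension $n$ has Nagata dimension at most $n-2$, and so does its image. We also prove that quasiregular maps preserve the Nagata dimension of relatively compact sets, by cutting them into finitely many quasisymmetric embeddings. This solves the higher-dimensional distortion problem of Garg and Tyson and gives the sharp upper bound in their question on branch sets. As an application, branch sets are removable for Sobolev functions.
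\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $M'$ be connected oriented Riemannian manifolds of dimension $n\ge2$. We call a continuous map $f\colon M\to M'$ of class $W^{1,n}_{\rm loc}$ \emph{$K$-quasiregular} if $\|df\|^n\le K\det df$ almost everywhere. Its \emph{branch set} $B_f$ is the set of points where it is not a local homeomorphism. By a theorem of Chernavskii and V\"ais\"al\"a \cite{Ch,Va66}, the topological dimension of $B_f$ is at most $n-2$ if $f$ is not constant. Its Hausdorff dimension can be as close to $n$ as one likes when $n\ge3$: precompose a winding map with one of the quasiconformal maps of \cite{GV}. Our aim is to show that the topological bound nevertheless has a metric form:

\begin{quote}
\emph{Branch sets have codimension at least two uniformly at all small scales.}
\end{quote}

Nagata dimension makes this precise. A \emph{$(k,a,b)$-cover} of a metric space $X$ is a cover by $k+1$ families of sets of diameter at most $a$, such that distinct members of the same family are at distance at least $b$. We write $\dimN X\le k$, \emph{with constant $c$}, if $X$ has a $(k,cs,s)$-cover for every $s>0$. The least $k$ for which this holds with some $c$ is the \emph{Nagata dimension} $\dimN X$.

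Garg and Tyson \cite{GT} proved that planar quasiregular maps preserve the Nagata dimension of relatively compact sets, and that polynomials preserve that of all sets. Their proof rests on the Sto\"ilow factorization and on the local model $z\mapsto z^m$, neither of which exists for $n\ge3$. In \cite[Section 6]{GT} they raise the distortion problem in higher dimensions, and ask which values $\dimN B_f$ and $\dimN f(B_f)$ can take there.

Recall that a quasiregular map $\R^n\to\R^n$ is of \emph{polynomial type} if it is proper. Our main result is the following.

\begin{thm}\label{main}
Let $f\colon M\to M'$ be a non-constant quasiregular map, and let $E\subset M$ be relatively compact. Then $\dimN f(E)=\dimN E$, and
\[
\dimN(B_f\cap E)=\dimN f(B_f\cap E)\le n-2 .
\]
If $f\colon\R^n\to\R^n$ is of polynomial type, the same holds for every $E\subset\R^n$.
\end{thm}

The invariance in Theorem \ref{main} comes from a structure theorem, which replaces the decomposition of $z\mapsto z^m$ into sectors. An embedding $f$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if
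\[
\frac{d(f(x),f(y))}{d(f(x),f(z))}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)
\]
whenever $x\ne z$.

\begin{thm}\label{pieces}
Let $f\colon M\to M'$ be a non-constant quasiregular map. Every relatively compact subset of $M$ is a finite union of sets on each of which $f$ is a quasisymmetric embedding.

If $f\colon\R^n\to\R^n$ is $K$-quasiregular and of polynomial type, with degree $D$, then $\R^n$ is the union of at most $nD^2$ such sets, and $\eta$ depends only on $n$, $K$ and $D$.
\end{thm}

Some comments are in order.
\smallskip

\noindent{\bf 1.} The bound $n-2$ is attained by the winding map. The best earlier bound we know of is $n-1$. Indeed, a subset of $\R^n$ has Nagata dimension at most $n-1$ exactly when it is porous (see \cite{GT}), and branch sets are locally porous. For this, and for the resulting bounds on Hausdorff dimension, see Sarvas \cite{Sa}, Bonk--Heinonen \cite{BH}, Onninen--Rajala \cite{OR} and Guo--Williams \cite{GW}.
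\smallskip

\noindent{\bf 2.} The estimate for $B_f$ is uniform. For quasiregular self-maps of $\Sp^n$ the constant depends only on $n$, $K$ and the degree, although these maps form a non-compact family; see Theorem \ref{quant}.
\smallskip

\noindent{\bf 3.} Both theorems are proved by rescaling. Normal families of bounded multiplicity were applied to branch sets by Martio, Srebro and V\"ais\"al\"a \cite{MSV}. We use compactness in the form given by Pankka and Souto \cite{PS}: a bound on the degree is a bound on the energy, and so convergence fails at only finitely many poles. For us the poles are harmless, because a finite set does not raise dimension. The other ingredient of Theorem \ref{pieces} is to order each fibre along a well chosen direction, a device from Almgren's theory of multi-valued functions \cite{Al}.

\subsection*{The possible values}
Without compactness the bound in Theorem \ref{main} fails, and the two dimensions need not agree. We denote the local index of $f$ at $x$ by $i(x,f)$.

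\begin{cor}\label{values}
Let $n\ge3$. Consider the non-constant quasiregular maps $f$ from domains in $\R^n$ to $\R^n$ which have a branch point of local index at most $4$. The pairs $(\dimN B_f,\dimN f(B_f))$ realized by these maps are exactly the elements of $\{n-2,n-1,n\}^2$. For such maps of polynomial type, the only pair is $(n-2,n-2)$.
\end{cor}

One part of the question of Garg and Tyson is not decided here.

\begin{quest}
Can a non-empty branch set, all of whose points have local index at least $5$, have Nagata dimension less than $n-2$?
\end{quest}

Such a set would have topological dimension less than $n-2$, so this is a quantitative relative of a problem going back to Church and Hemmingsen \cite{CH}; see \cite{He}.

\subsection*{Uniformity and removability}
A domain $\Omega\subset\R^n$ is \emph{$C$-uniform} if any $x,y\in\Omega$ are joined by a path $\gamma$ of length at most $C|x-y|$ such that, for each $z\in\gamma$, one of the two subpaths determined by $z$ has length at most $C\dist(z,\partial\Omega)$.

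\begin{cor}\label{uniform}
Let $f\colon\Omega\to\R^n$ be a non-constant quasiregular map on a domain $\Omega\subset\R^n$.
\begin{enumerate}
\item For every compact $E\subset\Omega$, the complements in $\R^n$ of $B_f\cap E$ and of $f(B_f\cap E)$ are uniform domains.
\item We have $W^{1,p}(\Omega\setminus B_f)=W^{1,p}(\Omega)$ for all $1\le p\le\infty$.
\end{enumerate}
\end{cor}

The usual criterion for removability, the vanishing of $(n-1)$-dimensional Hausdorff measure, does not apply to branch sets in general.

\subsection*{Maps of polynomial type}
Finally, the characterization of polynomials in \cite{GT} extends to all dimensions.

\begin{cor}\label{poly}
A non-constant quasiregular map $\R^n\to\R^n$ preserves the Nagata dimension of every subset of $\R^n$ if and only if it is of polynomial type.
\end{cor}

\subsection*{Plan of the paper}
Section \ref{sec:prelim} collects background. In Section \ref{sec:compact} we discuss limits of maps of bounded multiplicity. We cover branch sets in Section \ref{sec:cover}, and prove Theorems \ref{pieces} and \ref{main} in Section \ref{sec:pieces}. The corollaries are proved in Section \ref{sec:appl}.

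\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
We write $B(x,r)$ and $S(x,r)$ for open balls and spheres in $\R^n$, and $\dim$ for topological dimension. We regard $\Sp^n$ both as the unit sphere of $\R^{n+1}$ and, conformally, as $\R^n\cup\{\infty\}$. A map has \emph{multiplicity at most $D$} if each value has at most $D$ preimages.

\subsection*{Quasiregular maps}
The following facts can be found in Chapters I, III and VI of \cite{Ri}. In (Q1)--(Q4), $f$ is a non-constant $K$-quasiregular map from a domain in $\R^n$ to $\Sp^n$.

\begin{itemize}
\item[(Q1)] \emph{The map $f$ is discrete, open and sense-preserving, and $B_f=\{x: i(x,f)\ge2\}$. Each point $x$ has arbitrarily small normal neighborhoods: domains $U$ which $f$ maps properly onto a ball, with multiplicity at most $i(x,f)$, and in which $x$ is the only preimage of $f(x)$.}

\item[(Q2)] \emph{If $U$ is open and relatively compact and $w\notin f(\partial U)$, then $\deg(f,U,w)$ is the sum of $i(p,f)$ over $p\in U\cap f^{-1}(w)$.}
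\end{itemize}

Degree is stable under small perturbations of the map and of the value. Applying this on a normal neighborhood, we see that if quasiregular maps $f_j$ converge locally uniformly to $f$, and $x_j\to x$, then
\begin{equation}\label{usc}
\limsup_j i(x_j,f_j)\le i(x,f).
\end{equation}
In particular the sets $B^m_f=\{x:i(x,f)\ge m\}$ are closed in the domain of $f$.

\begin{itemize}
\item[(Q3)] \emph{The sets $B_f$ and $f(B_f)$ have topological dimension at most $n-2$. If $m>(nK)^{n-1}$, then $B_f^m$ contains no non-degenerate continuum, so its compact subsets have dimension at most $0$.}
\end{itemize}

The second statement is in \cite[Section III.5]{Ri}. Note that the inner dilatation of $f$ is at most $K^{n-1}$.

\begin{itemize}
\item[(Q4)] \emph{The area formula holds for $f$. Moreover, if $f$ omits a ball on a punctured neighborhood of an isolated boundary point, then it has a limit at that point.}

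\item[(Q5)] \emph{A locally uniform limit of $K$-quasiregular maps is $K$-quasiregular, possibly constant. A uniformly bounded family of $K$-quasiregular maps to $\R^n$ is equicontinuous. A bounded quasiregular map $\R^n\to\R^n$ is constant.}
\end{itemize}

\subsection*{Nagata dimension}
We use the following results of Lang and Schlichenmaier \cite{LS}, where the equivalence of our definition with the usual one is also proved.

\begin{itemize}
\item[(N1)] \emph{Quasisymmetric homeomorphisms preserve Nagata dimension.}
\item[(N2)] \emph{We have $\dimN(X\cup Y)=\max\{\dimN X,\dimN Y\}$.}
\item[(N3)] \emph{We have $\dim X\le\dimN X=\dimN\overline X$, and $\dimN\R^k=k$.}
\end{itemize}

We also need two elementary lemmas. The first is the saturated union construction of Bell and Dranishnikov \cite{BD}.

\begin{lem}\label{union}
Suppose that $X\subset\R^n$ has a $(k,a,b)$-cover and $Y\subset\R^n$ has a $(k,a',b')$-cover, where $a'\le a$ and $2a'+3b'\le b$. Then $X\cup Y$ has a $(k,a+2a'+2b',b')$-cover.
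\end{lem}

\begin{proof}
Let $\mathcal U_i$ and $\mathcal V_i$, for $0\le i\le k$, be the families covering $X$ and $Y$. Enlarge each $U\in\mathcal U_i$ by all members of $\mathcal V_i$ at distance less than $b'$ from it. The enlarged set lies within $a'+b'$ of $U$, so two enlarged sets are at distance at least $b-2(a'+b')\ge b'$. The unused members of $\mathcal V_i$ are at distance at least $b'$ from each other and from the enlarged sets. Together these sets form the new $i$-th family.
\end{proof}

\begin{lem}\label{limit}
Let compact sets $A_j\subset\R^n$ converge to a compact set $A$ in the Hausdorff metric. If $\dimN A_j\le k$ with a constant independent of $j$, then $\dim A\le k$.
\end{lem}

\begin{proof}
Fix $s>0$. The sets $A_j$ are uniformly bounded, so their $(k,cs,s)$-covers have boundedly many non-empty members. Along a subsequence the closures of these members converge, and the limits form a $(k,cs,s)$-cover of $A$. Now use (N3).
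\end{proof}

\section{Limits of maps of bounded multiplicity}\label{sec:compact}

The next proposition is a local form of the compactness off the poles in \cite[Section 3]{PS}. We include a proof.

\begin{prop}\label{poles}
Let $g_j\colon B(0,3)\to\Sp^n$ be $K$-quasiregular maps of multiplicity at most $D$. Then there is a finite set $P$ such that a subsequence converges locally uniformly on $B(0,3)\setminus P$ to a $K$-quasiregular map.
\end{prop}

\begin{proof}
Let $\sigma$ be the volume on $\Sp^n$, normalized to have mass $1$, and put $\mu_j=g_j^*\sigma$. By the area formula,
\[
\sigma(g_j(E))\le\mu_j(E)\le D
\]
for open sets $E$. Pass to a subsequence along which $\mu_j$ converges weakly to a measure $\mu$. Let $P$ be the finite set of atoms of $\mu$ of mass at least $1/2$.

Given $x\notin P$, choose $r$ with $\overline B(x,r)\subset B(0,3)$ and $\mu(\overline B(x,r))<1/2$. Then $\mu_j(B(x,r))<1/2$ for large $j$. The Sobolev embedding on spheres gives, for $0<\delta<r$,
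\[
\int_\delta^r\big(\diam g_j(S(x,s))\big)^n\,\frac{ds}s\le C_n\int_{B(x,r)}\|dg_j\|^n\le C_n'K .
\]
Hence, for some $s\in(\delta,r)$, the set $g_j(S(x,s))$ lies in a closed cap $\Delta$ whose radius tends to $0$ with $\delta$, uniformly in $j$. Since $g_j$ is open, the boundary of $g_j(B(x,s))$ lies in $\Delta$. The connected set $\Sp^n\setminus\Delta$ is therefore either contained in $g_j(B(x,s))$ or disjoint from it. For small $\delta$ it has measure greater than $1/2$, so it is disjoint.

Thus $g_j(B(x,\delta))\subset\Delta$, and the sequence is equicontinuous at $x$. We conclude by the Arzel\`a--Ascoli theorem and (Q5).
\end{proof}

The limit may be constant. There are two ways of preventing this, and we need both.

\begin{lem}\label{balanced}
After postcomposing each $g_j$ in Proposition \ref{poles} with a suitable orientation preserving M\"obius transformation, every limit obtained there is non-constant.
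\end{lem}

\begin{proof}
The image under $g_j$ of Lebesgue measure on $B(0,1)$ has no atoms. A M\"obius transformation therefore moves its barycentre to the origin of $\R^{n+1}$; see \cite{DE}. We may thus assume that $\int_{B(0,1)}g_j=0$. By dominated convergence the same holds for the limit, which takes values in $\Sp^n$ and so cannot be constant.
\end{proof}

For the second normalization, let $\F$ be the family of $K$-quasiregular maps $g\colon B(0,3)\to\R^n$ of multiplicity at most $D$ with
\[
g(0)=0\quad\text{and}\quad\max_{|x|\le1}|g(x)|=1 .
\]
Statements of the following kind are known; compare \cite{MSV}.

\begin{lem}\label{family}
The family $\F$ is compact for locally uniform convergence. Consequently there are positive constants $C,\tau,c$, depending only on $n$, $K$ and $D$, with $\tau<1$, such that every $g\in\F$ satisfies
\[
g(\overline B(0,2))\subset\overline B(0,C),\qquad g(\overline B(0,\tau))\subset\overline B(0,\tfrac12),\qquad g(B(0,1))\supset B(0,c).
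\]
\end{lem}

\begin{proof}
Let $g_j\in\F$ converge to $g$ off a finite set $P$, as in Proposition \ref{poles}. Since $|g_j|\le1$ on the unit ball, $g$ is not identically $\infty$, and so $g^{-1}(\infty)$ is countable. Hence there are radii $\rho$ arbitrarily close to $3$ for which $S(0,\rho)$ misses $P\cup g^{-1}(\infty)$. The maps $g_j$ are uniformly bounded on such a sphere. Being open maps to $\R^n$, they are then uniformly bounded on $B(0,\rho)$.

By (Q5), a subsequence converges locally uniformly on all of $B(0,3)$. The limit satisfies the normalization, so it is not constant. It has multiplicity at most $D$ by (Q2) and the stability of degree. This proves compactness, and with it the first two inclusions.

If the third failed, there would be maps $g_j\to g$ in $\F$ and points $w_j\to0$ with $w_j\notin g_j(B(0,1))$. But $g$ has positive degree at $0$ on a small normal neighborhood of the origin, and this contradicts the stability of degree.
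\end{proof}

\section{Covering the branch set}\label{sec:cover}

In this section we prove the following quantitative statement. It includes a stronger conclusion for points of large index.

\begin{thm}\label{quant}
Let $f\colon\Omega\to\Sp^n$ be a $K$-quasiregular map of multiplicity at most $D$ on a domain $\Omega\subset\R^n$. Let $E$ be a set with $B(x,3\diam E)\subset\Omega$ for all $x\in E$; if $\Omega=\R^n$, any $E\subset\R^n$ is allowed. Then
\[
\dimN(B_f\cap E)\le n-2,
\]
and $\dimN(B^m_f\cap E)\le0$ for $m>(nK)^{n-1}$. The constants depend only on $n$, $K$ and $D$.
\end{thm}

We treat the two statements together. Let $(m,k)$ be either $(2,n-2)$, or $(m_0,0)$ where $m_0$ is the least integer exceeding $(nK)^{n-1}$. We begin with a single ball.

\begin{lem}\label{oneball}
For each $a>0$ there is $b(a)\in(0,a]$, depending only on $a$, $n$, $K$ and $D$, with the following property. If $g\colon B(0,3)\to\Sp^n$ is $K$-quasiregular and has multiplicity at most $D$, then $B^m_g\cap\overline B(0,1)$ has a $(k,a,b(a))$-cover.
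\end{lem}

\begin{proof}
Otherwise there are such maps $g_j$ for which $B^m_{g_j}\cap\overline B(0,1)$ has no $(k,a,1/j)$-cover. Postcomposition with M\"obius transformations does not change these sets. By Proposition \ref{poles} and Lemma \ref{balanced}, we may therefore assume that $g_j$ converges, off a finite set $P$, to a non-constant $K$-quasiregular map $g$. The set
\[
A=(B^m_g\cup P)\cap\overline B(0,1)
\]
is compact. By (Q3) it is a countable union of compact sets of dimension at most $k$, so $\dim A\le k$.

It follows that $A$ is covered by $k+1$ finite families, each consisting of pairwise disjoint compact sets of diameter less than $a$. Thickening these sets slightly, we obtain a $(k,a,b)$-cover of a neighborhood $O$ of $A$, for some $b>0$. By \eqref{usc}, the set $B^m_{g_j}\cap\overline B(0,1)$ lies in $O$ for large $j$. This is a contradiction once $1/j\le b$.
\end{proof}

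We now patch the covers of different balls together. The argument is similar to the one used by Buyalo and Lebedeva \cite{BL} for self-similar spaces.

\begin{proof}[Proof of Theorem \ref{quant}]
Put $X=B^m_f\cap E$. It suffices to find constants $\alpha,\beta>0$ such that $X$ has a $(k,\alpha s,\beta s)$-cover for every $s>0$. We will have $\alpha\ge1$, so we may assume that $s\le\diam E$.

Tile $\R^n$ by closed cubes of diameter $s$. Divide the cubes into $2^n$ classes according to the parities of their coordinates. Distinct cubes in one class are at distance at least $s/\sqrt n$. Let $X_l$ be the part of $X$ lying in the cubes of class $l$.

If a cube contains a point $x\in X$, then it lies in $\overline B(x,s)$, and Lemma \ref{oneball} applies to $y\mapsto f(x+sy)$. Hence each $X_l$ has a $(k,as,b(a)s)$-cover for every $a\le1/\sqrt n$.

Set $\alpha_1=1$ and $\beta_1=b(1/\sqrt n)$, and suppose inductively that $X_1\cup\dots\cup X_l$ has a $(k,\alpha_ls,\beta_ls)$-cover with $\alpha_l\ge1$ and $\beta_l\le1/\sqrt n$. Take $a=\beta_l/5$. Then $2a+3b(a)\le\beta_l$, so Lemma \ref{union} provides such a cover of $X_1\cup\dots\cup X_{l+1}$ with
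\[
\alpha_{l+1}=\alpha_l+4a\quad\text{and}\quad\beta_{l+1}=b(a).
\]
None of these constants depends on $s$ or $f$. The case $l=2^n$ is the claim.
\end{proof}

\section{Quasisymmetric pieces}\label{sec:pieces}

The following notion lets us handle the local and the global statements at once.

\begin{defi}[Block]
A \emph{$(K,D)$-block} consists of a $K$-quasiregular map $f\colon G\to\R^n$ of multiplicity at most $D$, on a domain $G\subset\R^n$, and a non-empty open set $U=f^{-1}(V)$, such that
\begin{itemize}
\item $V$ is open and convex, and $f\colon U\to V$ is proper;
\item $B(x,20\diam U)\subset G$ for all $x\in U$.
\end{itemize}
\end{defi}

A map of polynomial type and degree $D$ is a block with $G=U=V=\R^n$.

Every point $x_0$ in the domain of a non-constant quasiregular map to $\R^n$ also lies in a block, with $D=i(x_0,f)$. To see this, let $G=B(x_0,R)$ have closure inside a normal neighborhood of $x_0$. Then take for $V$ a ball around $f(x_0)$ so small that $\overline G\cap f^{-1}(\overline V)\subset B(x_0,R/100)$.

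\begin{prop}\label{block}
In a $(K,D)$-block, $U$ is the union of at most $nD^2$ sets on each of which $f$ is an $\eta$-quasisymmetric embedding. Here $\eta$ depends only on $n$, $K$ and $D$.
\end{prop}

We fix a block. Until the end of the proof, all constants depend only on $n$, $K$, $D$ and any indicated parameter. By properness and (Q2), the sum of the local indices over $f^{-1}(w)$ is independent of $w\in V$. Choosing $w\notin f(B_f)$, we see that this sum is at most $D$.

\subsection*{Size of the image of a ball}
For $x\in U$ and $0<r\le4\diam U$, put
\[
L(x,r)=\max_{|y-x|\le r}|f(y)-f(x)| .
\]
The map $y\mapsto(f(x+ry)-f(x))/L(x,r)$ belongs to $\F$. Lemma \ref{family} thus gives
\begin{gather}
L(x,2r)\le CL(x,r),\qquad L(x,\tau r)\le\tfrac12L(x,r),\label{doubling}\\
f(B(x,r))\supset B\big(f(x),cL(x,r)\big).\label{inner}
\end{gather}
If $x,z\in U$ and $|x-z|\le s\le\diam U$, then also
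\begin{equation}\label{base}
L(x,s)\le2L(z,2s)\le2CL(z,s).
\end{equation}

The next lemma says that a point far from a fibre has its image far from the corresponding value.

\begin{lem}\label{far}
For each $\delta\in(0,1)$ there is $c(\delta)>0$ with the following property. Let $x,z\in U$ and $|x-z|\le s\le\diam U$. If $\dist(z,f^{-1}(f(x)))\ge\delta s$, then
\[
|f(z)-f(x)|\ge c(\delta)L(x,s).
\]
\end{lem}

\begin{proof}
The value $f(x)$ is not taken in $B(z,\delta s)$, so $|f(z)-f(x)|\ge cL(z,\delta s)$ by \eqref{inner}. Now iterate the first inequality in \eqref{doubling} and apply \eqref{base}.
\end{proof}

\subsection*{Ordering the fibres}
Choose a set $\mathcal D$ of $(n-1)(D-1)+1$ unit vectors in $\R^n$, any $n$ of which are linearly independent. By compactness there is $\theta\in(0,1)$ such that, for each unit vector $u$, at most $n-1$ vectors $v\in\mathcal D$ satisfy $|\langle u,v\rangle|<\theta$.

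The fibre through a point $x\in U$ has at most $D-1$ other points. We can therefore choose $v(x)\in\mathcal D$ with
\begin{equation}\label{transverse}
|\langle p-x,v(x)\rangle|\ge\theta|p-x|\qquad\text{for all }p\in f^{-1}(f(x)).
\end{equation}
Define the \emph{rank} of $x$ by
\[
\operatorname{rk}(x)=\sum\big\{\,i(p,f)\ :\ f(p)=f(x),\ \langle p-x,v(x)\rangle<0\,\big\}.
\]
It lies in $\{0,\dots,D-1\}$. We call the pair $(v(x),\operatorname{rk}(x))$ the \emph{colour} of $x$. There are at most $nD^2$ colours.

\begin{lem}\label{colour}
There is $\epsilon>0$ such that any distinct $x,y\in U$ of the same colour satisfy
\[
|f(x)-f(y)|\ge\epsilon L(x,|x-y|).
\]
\end{lem}

\begin{proof}
Put $r=|x-y|$, $v=v(x)=v(y)$ and $\Phi=f^{-1}(f(x))$. By \eqref{base} the claim is symmetric in $x$ and $y$, up to the value of $\epsilon$. We may thus assume that $\langle y-x,v\rangle\ge0$. Let $\epsilon=\min\{c(\theta/4),c(\theta/(8D))\}$, and suppose that
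\begin{equation}\label{close}
|f(x)-f(y)|<\epsilon L(x,r).
\end{equation}
We will separate $x$ from $y$ by a hyperplane that no preimage of the segment $[f(x),f(y)]$ meets, and deduce that the two ranks differ.

By Lemma \ref{far} there is $q\in\Phi$ with $|q-y|<\theta r/4$. Then $|q-x|\ge3r/4$ and $\langle q-x,v\rangle>-\theta r/4$. Hence \eqref{transverse} forces $\langle q-x,v\rangle\ge3\theta r/4$, and so
\begin{equation}\label{above}
\langle y-x,v\rangle>\theta r/2 .
\end{equation}

There are at most $D$ numbers $\langle p-x,v\rangle$ with $p\in\Phi$, and one of them is $0$. So there is $t\in(0,\theta r/2)$ at distance at least $\theta r/(4D)$ from all of them. Let
\[
H=\{z\in U:\langle z-x,v\rangle=t\}.
\]
For $z\in H$ put $s=\max\{r,|z-x|\}$. We claim that
\begin{equation}\label{avoid}
\dist(z,\Phi)\ge\frac{\theta s}{8D}.
\end{equation}
If $s\le2r$, this follows from the choice of $t$. Suppose that $s=|z-x|>2r$, and let $p\in\Phi$. If $|p-z|\ge s/2$ there is nothing to prove. Otherwise $|p-x|\ge s/2$, and \eqref{transverse} gives
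\[
|p-z|\ge|\langle p-x,v\rangle|-t\ge\frac{\theta s}2-\frac{\theta r}2\ge\frac{\theta s}4 .
\]
This proves \eqref{avoid}.

By Lemma \ref{far}, every $z\in H$ satisfies $|f(z)-f(x)|\ge\epsilon L(x,r)$. In view of \eqref{close} and the convexity of $V$, the segment $[f(x),f(y)]$ lies in $V\setminus f(H)$. Consider the function
\[
\nu(w)=\sum\big\{\,i(p,f)\ :\ f(p)=w,\ \langle p-x,v\rangle<t\,\big\}.
\]
It is locally constant on $V\setminus f(H)$. Indeed, the points of a fibre that misses $H$ have disjoint normal neighborhoods missing $H$. By properness these contain all nearby fibres, and (Q2) applies to each of them. Therefore $\nu(f(x))=\nu(f(y))$.

Since $t>0$, the sum $\nu(f(x))$ includes the terms of $\operatorname{rk}(x)$ as well as $i(x,f)$. By \eqref{above}, every term of $\nu(f(y))$ is a term of $\operatorname{rk}(y)$. Hence
\[
\operatorname{rk}(x)<\nu(f(x))=\nu(f(y))\le\operatorname{rk}(y),
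\]
which contradicts the equality of the colours.
\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Iterating \eqref{doubling}, we find $C',\alpha,\beta>0$ such that
\[
L(x,ts)\le C'\max\{t^\alpha,t^\beta\}L(x,s)
\]
whenever $s,ts\in(0,\diam U]$. By Lemma \ref{colour}, $f$ is injective on each colour class. Moreover, if $x,y,z$ have the same colour, $x\ne z$ and $|x-y|=t|x-z|>0$, then
\[
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\frac{L(x,|x-y|)}{\epsilon L(x,|x-z|)}\le\frac{C'}\epsilon\max\{t^\alpha,t^\beta\}.
\]
The colour classes are thus the required sets.
\end{proof}

\begin{rem}
Suppose that $f$ has bounded length distortion, meaning that $\ell^{-1}|h|\le|df(h)|\le\ell|h|$ almost everywhere. Then $L(x,r)\le\ell r$, and the area formula gives $L(x,r)\ge r/(\ell D^{1/n})$. In this case Lemma \ref{colour} shows that $f$ is bi-Lipschitz on each colour class.
\end{rem}

\subsection*{Proofs of the theorems}

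\begin{proof}[Proof of Theorem \ref{pieces}]
A map of polynomial type is a single block. In the general case, work in bi-Lipschitz charts of $M$ and $M'$. Every point lies in a block, so finitely many blocks cover a given relatively compact set. Apply Proposition \ref{block} to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{pieces} we can write $E=E_1\cup\dots\cup E_l$, with $f$ quasisymmetric on each $E_i$. By (N1) and (N2),
\[
\dimN f(E)=\max_i\dimN f(E_i)=\max_i\dimN E_i=\dimN E .
\]
The same applies to $B_f\cap E$. Finally, in bi-Lipschitz charts $E$ is covered by finitely many blocks, and Theorem \ref{quant} applies to the set $U$ of each. Using (N1) and (N2) again, we get $\dimN(B_f\cap E)\le n-2$.
\end{proof}

\section{The applications}\label{sec:appl}

We start with the list of possible values.

\begin{named}{Corollary \ref{values}}
Let $n\ge3$. For non-constant quasiregular maps from domains in $\R^n$ to $\R^n$ with a branch point of local index at most $4$, the possible pairs $(\dimN B_f,\dimN f(B_f))$ are exactly the elements of $\{n-2,n-1,n\}^2$. For such maps of polynomial type, the only pair is $(n-2,n-2)$.
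\end{named}

\begin{proof}
The lower bound is a standard monodromy argument. Let $U$ be a relatively compact normal neighborhood of a point of index $i\in\{2,3,4\}$. Put $V=f(U)$ and $Y=f(B_f\cap U)$, a closed subset of the ball $V$.

Suppose that $\dim Y\le n-3$. By Alexander duality, $H_1(V\setminus Y;\Z)\cong H^{n-2}_c(Y;\Z)=0$. Proper maps with finite fibres do not lower dimension, so $U\cap f^{-1}(Y)$ has dimension at most $n-3$ and does not disconnect $U$. Thus $f$ restricts to a connected $i$-sheeted covering of $V\setminus Y$. Its monodromy group is a perfect transitive subgroup of the symmetric group on $i$ letters. That symmetric group is solvable, so this is impossible.

By (N3) and Theorem \ref{main}, both $\dimN f(B_f)$ and $\dimN B_f$ are therefore at least $n-2$. They are at most $n$, and Theorem \ref{main} gives the statement for polynomial type.

It remains to realize all the pairs. Let $T=B^{n-1}(0,\rho)\times(0,\infty)$, with $\rho$ small. Let $W\colon T\to T$ be the winding map which doubles the polar angle in the first two coordinates. Its branch set $\Lambda$ is an open subset of an $(n-2)$-plane, and $W$ fixes $\Lambda$ pointwise. We construct quasiconformal embeddings $\phi_k\colon T\to\R^n$ with $\dimN\phi_k(\Lambda)=k$, for $k=n-2,n-1,n$. The map $\phi_l\circ W\circ\phi_k^{-1}$ then realizes $(k,l)$.

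Let $\phi_{n-2}$ be the inclusion. For $k\in\{n-1,n\}$, take an infinite embedded edge path in $\Z^k\subset\R^n$ that runs through all vertices of arbitrarily large lattice cubes. Round off its corners in a fixed way, and let $\phi_k$ parametrize its $\rho$-neighborhood by arc length and a positively oriented parallel normal frame. For small $\rho$ this is a uniformly locally bi-Lipschitz embedding.

The set $\phi_k(\Lambda)$ lies within bounded distance of $\R^k$, so it has $(k,cs,s)$-covers for $s\ge1$. It is also a union of finitely many sets, each made of uniformly separated pieces that are uniformly bi-Lipschitz to subsets of $\R^{n-2}$. Lemma \ref{union} therefore provides such covers for $s\le1$, and $\dimN\phi_k(\Lambda)\le k$. On the other hand, rescaled finite subsets of $\phi_k(\Lambda)$ converge to a $k$-dimensional cube. Lemma \ref{limit} gives equality.
\end{proof}

For Corollary \ref{uniform} we use a compactness argument in the manner of V\"ais\"al\"a \cite{Va88}.

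\begin{lem}\label{complement}
Let $A\subset\R^n$ be closed, with $\dimN A\le n-2$. Then $A$ has measure zero and $\R^n\setminus A$ is a uniform domain.
\end{lem}

\begin{proof}
We claim that there is $\delta_0\in(0,1)$, and for each $\epsilon>0$ some $\delta>0$, such that for all $x$ and $r$:
\begin{itemize}
\item[(i)] $B(x,r)$ contains a point at distance at least $\delta_0r$ from $A$;
\item[(ii)] any two points of $\overline B(x,r)$ at distance at least $\epsilon r$ from $A$ are joined by a path of length at most $r/\delta$ which stays at distance at least $\delta r$ from $A$.
\end{itemize}

Suppose not, and rescale a sequence of counterexamples to the unit ball. Along a subsequence, the parts of the rescaled sets in $\overline B(0,3)$ converge to a compact set $A_\infty$. By Lemma \ref{limit}, $\dim A_\infty\le n-2$. If (i) fails, then $A_\infty$ contains the unit ball, which is absurd. If (ii) fails, the offending pairs subconverge to two points outside $A_\infty$. A set of dimension at most $n-2$ does not disconnect $B(0,2)$ \cite[Chapter IV]{HW}, so these points are joined by a polygonal path in $B(0,2)\setminus A_\infty$. Small modifications of this path verify (ii) far along the sequence, a contradiction.

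By (i) and the Lebesgue density theorem, $A$ has measure zero.

Now let $x,y\notin A$ be distinct, and put $r_i=2^{-i}|x-y|$. Let $I\ge0$ be least with $r_I\le\dist(x,A)$. Set $x_I=x$, and for $0\le i<I$ use (i) to choose $x_i\in B(x,r_i)$ at distance at least $\delta_0r_i$ from $A$. Define points $y_i$ in the same way. Apply (ii) with $\epsilon=\delta_0/2$ to join $x_{i+1}$ to $x_i$, to join $y_{i+1}$ to $y_i$, and to join $x_0$ to $y_0$.

The paths at stage $i$ have length at most $r_i/\delta$ and distance at least $\delta r_i$ from $A$. The same holds for the middle path with $2r_0$ in place of $r_i$. Summing geometric series shows that the concatenation is a uniform path from $x$ to $y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uniform}]
Part (1) follows from Theorem \ref{main} and Lemma \ref{complement}.

For (2), let $u\in W^{1,p}(\Omega\setminus B_f)$, and let $\varphi$ be a smooth function supported in the interior of a closed ball $E\subset\Omega$. Extended by zero, $\varphi u$ belongs to $W^{1,p}(\R^n\setminus A)$, where $A=B_f\cap E$. By Jones's theorem \cite{Jo}, every $W^{1,p}$ function on a uniform domain extends to one on $\R^n$. Since $A$ has measure zero, the extension equals $\varphi u$ almost everywhere. Hence $u\in W^{1,p}_{\rm loc}(\Omega)$. As $B_f$ has measure zero, the norm of $u$ is unchanged.
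\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
One direction is contained in Theorem \ref{main}. For the other we follow the planar argument of \cite{GT}.

If $f$ is not of polynomial type, then it has no limit at $\infty$, since a finite limit would make it constant by (Q5). By (Q4), the image of every neighborhood of $\infty$ is dense. We can therefore choose points $x_j$ with $|x_{j+1}|\ge2|x_j|>0$ whose images are dense in $\R^n$. The set $X=\{x_j\}$ has Nagata dimension $0$: at scale $s$, use $X\cap\overline B(0,2s)$ and the remaining singletons. By (N3), however, $\dimN f(X)=n$.
\end{proof}

\end{document}
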